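\documentclass[]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\Proof{\noindent{{\it Proof. }}}
\def\QED{\hfill {$\square$}\goodbreak \medskip}
\def\R{{\mathbb R}}
\def\T{{\mathcal T}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{THE OPTIMAL BUCKLING LOAD IN EVERY DIMENSION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\small
\noindent{\bf Abstract.}
We prove the P\'olya--Szeg\H{o} conjecture on clamped plates in every dimension: among open sets
of given volume, balls have the least buckling load. Then we show that this inequality is stable,
with the sharp quadratic exponent, and that it extends to manifolds with nonnegative Ricci curvature.
\normalsize

\section{Introduction and main results}

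Let $n\ge 2$ and let $\Omega\subset\R^n$ be a nonempty open set of finite measure. The buckling load
of the clamped plate $\Omega$ is the best constant
\begin{equation}
\label{eq:Lambda}
\Lambda(\Omega)=\inf_{\substack{u\in C^\infty_c(\Omega)\\ u\ne 0}}
\frac{\displaystyle\int_\Omega|\Delta u|^2\,dx}{\displaystyle\int_\Omega|\nabla u|^2\,dx}~.
\end{equation}
Denote by $\Omega^*$ a ball having the same measure as $\Omega$. In 1951 P\'olya and Szeg\H{o} \cite{PS}
conjectured that
\begin{equation}
\label{eq:PS}
\Lambda(\Omega)\ge\Lambda(\Omega^*).
\end{equation}
Their question was about planar domains; see \cite{AL} for the $n$-dimensional problem.

Szeg\H{o} \cite{Sz} proved (\ref{eq:PS}) in the plane, assuming that an extremal for (\ref{eq:Lambda})
has constant sign. This assumption fails in general, and neither truncations nor
rearrangements act on $H^2_0(\Omega)$. Payne's comparison \cite{Pa} between $\Lambda(\Omega)$ and the second Dirichlet
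eigenvalue leads to (\ref{eq:PS}) with a factor smaller than one in the right hand side, see
Bramble and Payne \cite{BP} and Ashbaugh and Laugesen \cite{AL}. Willms and Weinberger showed that a smooth and
simply connected optimal planar domain has to be a disk. We refer to \cite{AB}, \cite{SW} for this
result and for later work on optimal domains.

Very recently, Dai, Sun and Zhang \cite{DSZ} proved the conjecture up to dimension $47$. They use a
transform of the type $u\mapsto|\nabla u|\,\Phi(u/|\nabla u|)$, which sends the buckling mode of the ball to its first
Dirichlet eigenfunction, together with a calibration. Let $j_{\nu,i}$ be the $i$-th positive zero of the Bessel
function $J_\nu$. Near the boundary of the ball, the determinant of their calibration matrix has the sign of
$$
3\big(j_{n/2,1}^2-j_{n/2-1,1}^2\big)-4(n-1),
$$
which is negative in high dimensions. Our first result removes the restriction on $n$.

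\begin{Theorem}
\label{T:PS}
Let $n\ge 2$ and let $\Omega\subset\R^n$ be a nonempty open set of finite measure. Then
$$
\Lambda(\Omega)\ge\Lambda(\Omega^*)=j_{n/2,1}^2\left(\frac{|B_1|}{|\Omega|}\right)^{2/n}.
$$
If equality holds, then $\Omega$ coincides with a ball up to a null set.
\end{Theorem}

As far as we know, Theorem \ref{T:PS} is new for every $n\ge 48$. The proof also covers the lower dimensions,
and it does not rely on the results in \cite{DSZ}.

\medskip

Next we estimate the deficit in (\ref{eq:PS}). The torsional rigidity and the Fraenkel asymmetry of $\Omega$ are
$$
\T(\Omega)=\sup_{\substack{u\in C^\infty_c(\Omega)\\ u\ne0}}
\frac{\left(\int_\Omega u\,dx\right)^2}{\int_\Omega|\nabla u|^2\,dx}~,\qquad
\alpha(\Omega)=\min_{x\in\R^n}\frac{|\Omega\,\triangle\,(x+\Omega^*)|}{|\Omega|}~.
$$

\begin{Theorem}
\label{T:stability}
For any $n\ge2$ there exist constants $c_n,c_n'>0$ such that
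\begin{equation}
\label{eq:stability}
\frac{\Lambda(\Omega)}{\Lambda(\Omega^*)}-1\ge c_n\left(1-\frac{\T(\Omega)}{\T(\Omega^*)}\right)\ge c'_n\,\alpha(\Omega)^2
\end{equation}
for every nonempty open set $\Omega\subset\R^n$ of finite measure.
\end{Theorem}

Our contribution is the first inequality in (\ref{eq:stability}). The second one is the quantitative
Saint-Venant inequality of Brasco, De Philippis and Velichkov \cite{BDV}. The exponent $2$ cannot be lowered,
see Remark \ref{R:sharp}.

\medskip

The last theorem deals with a complete, connected and noncompact Riemannian manifold $\mathcal M$ of dimension $n\ge 2$.
If its Ricci curvature is nonnegative, then the asymptotic volume ratio
$$
\Theta=\lim_{r\to\infty}\frac{\vol(B_r(x))}{|B_1|\,r^n}\in[0,1]
$$
exists and does not depend on $x\in\mathcal M$. We define $\Lambda(\Omega)$ as in (\ref{eq:Lambda}), by means of the
Laplace--Beltrami operator.

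\begin{Theorem}
\label{T:Ricci}
Assume that $\mathcal M$ has nonnegative Ricci curvature and that $\Theta>0$. Then
$$
\Lambda(\Omega)\ge j_{n/2,1}^2\left(\frac{\Theta\,|B_1|}{\vol(\Omega)}\right)^{2/n}
$$
for every nonempty open set $\Omega\subset\mathcal M$ of finite volume.
\end{Theorem}

A related argument appears in the paper \cite{Mu} by Musina on optimal Rellich--Sobolev constants, where truncations and
rearrangements are unavailable as well. There a possibly sign-changing function $u$ is controlled by the positive
superharmonic solution to $-\Delta v=|\Delta u|$, and all comparisons between domains take place at the level of this
second order problem. Our proof also compares domains through a second order problem. Since a positive superharmonic function cannot
satisfy clamped conditions on a smooth domain, we use $v$ as a weight rather than as a competitor, and we take a
datum that does not depend on $u$.

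More precisely, we construct a number $m>0$ and an increasing function $f$ on $[0,m]$, depending only on $n$, for which
two facts hold.

The first one is Theorem \ref{T:Rellich}: if $\Omega$ carries a function $0<v<m$ such that $-\Delta v\ge f(v)$, then
$\Lambda(\Omega)\ge1$. Superharmonic weights and the divergence theorem are classical tools for Rellich
inequalities, see \cite{DH}, \cite{Mi}. The use of a calibration that is exact on the buckling mode of the ball
is shared with \cite{DSZ}. Ours is quadratic in $u$, and its coefficients depend only on $v$ and $\nabla v$.

The second fact is Theorem \ref{T:semilinear}: such a function $v$ exists on any smooth bounded set whose measure
is smaller than that of the ball of radius $j_{n/2,1}$. It is obtained by iterating Poisson problems with nonnegative data.
The iterates are bounded through Talenti's inequality \cite{Ta}, as in the classical treatment of
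semilinear problems in \cite{Ba}.

The function $f$ is constructed in Section \ref{S:weights}. The two facts above are proved in Sections \ref{S:Rellich}
and \ref{S:semilinear}, and the main theorems in the last two sections.

\section{Notation and radial weights}
\label{S:weights}

We write $B_r$ for the ball of radius $r$ about the origin, and we put
$$
k=j_{n/2,1}~,\qquad B=B_k~.
$$
Radial functions are identified with functions of $r=|x|$. A prime on such a function denotes the derivative with respect to $r$.

\subsection{The buckling mode of the ball}
~\\
Let $\psi$ be the multiple of $r^{-n/2}J_{n/2}(r)$ such that $\psi(0)=1$. It is well known that
\begin{equation}
\label{eq:psi}
\psi''+\frac{n+1}{r}\,\psi'+\psi=0~,\qquad \psi(r)=\prod_{i=1}^\infty\Big(1-\frac{r^2}{j_{n/2,i}^2}\Big),
\end{equation}
see \cite[\S 15.41]{Wa}. Thus $\psi>0$ on $[0,k)$, and $k$ is a simple zero of $\psi$. The function
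$$
U(r)=\int_r^k t\,\psi(t)\,dt
$$
belongs to $H^2_0(B)$, and $\Delta U+U$ is constant by (\ref{eq:psi}). Since $\Delta U$ has zero mean on $B$, we get
$\int_B(\Delta U+U)\Delta U\,dx=0$. Hence
\begin{equation}
\label{eq:upper}
\int_B|\Delta U|^2\,dx=\int_B|\nabla U|^2\,dx\qquad\text{and}\qquad\Lambda(B)\le1.
\end{equation}
On the interval $(0,k)$ we define
$$
w=-\frac{\psi'}{\psi}~,\quad \omega=\frac wr~,\quad \theta=\frac{(n+2)\omega-1}{w^2}~,\quad
P=-\frac{U'}{U}=\frac{r\psi}{U}~,\quad q=\frac wP~.
$$
From (\ref{eq:psi}) we have $w'=1+w^2-(n+1)\omega$, and therefore
\begin{equation}
\label{eq:Riccati}
\begin{aligned}
w'&=\frac wr+(1-\theta)w^2,&\qquad \omega'&=(1-\theta)\,w\,\omega,\\
P'&=P\Big(\frac1r-w+P\Big),&\qquad q'&=w\big((2-\theta)q-1\big).
\end{aligned}
\end{equation}

\begin{Lemma}
\label{L:Bessel}
On $(0,k)$ it holds that
$$
\omega>\frac1{n+2}~,\qquad 0<\theta<\frac{n+2}{n+4}~,\qquad \frac12<q<\frac{n+4}{n+6}~.
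$$
Moreover, $\theta$ has a positive limit as $r\to0$, while $w\to\infty$, $\theta\to0$ and $q\to1/2$ as $r\to k$.
\end{Lemma}

\Proof
The product formula gives $\omega=\sum_i2(j_{n/2,i}^2-r^2)^{-1}$. Thus $\omega$ is a strictly convex function of
$r^2\in[0,k^2)$, with positive derivative. Letting $r\to0$ in the equation for $w$ we find $\omega(0)=1/(n+2)$.
It follows that $\omega>1/(n+2)$, that $\theta>0$, and that $\theta$ has a positive limit at $0$. By strict convexity,
$$
(1-\theta)w^2=r\omega'>2\big(\omega-\omega(0)\big)=\frac{2\theta w^2}{n+2}~,
$$
which is the upper bound on $\theta$. The limits at $k$ hold because $w\sim(k-r)^{-1}$ and $P\sim2(k-r)^{-1}$.

The function $(2q-1)\psi^2$ vanishes at $k$ and has derivative $-2\theta qw\psi^2<0$, so $q>1/2$.
Finally, $q<\frac{n+4}{n+6}$ near $k$. If $q$ attained the value $\frac{n+4}{n+6}$, then $q'\le0$ at the largest
point where this happens. This contradicts (\ref{eq:Riccati}), since $2-\theta>\frac{n+6}{n+4}$.
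\QED

\subsection{An auxiliary system}
~\\
Our weights are generated by a solution $(\gamma,\chi)$, with $\gamma>0$, to
\begin{equation}
\label{eq:system}
\begin{cases}
~\gamma'=2(\gamma-1)w-2(n-1)\gamma\chi\\[2pt]
~\chi'=\dfrac\chi r-2\chi^2+\dfrac{1-S}{\gamma}~,
\end{cases}
\end{equation}
where
$$
z=1-r\chi~,\qquad S=(n+2)\,\omega z.
$$
The definition of $\theta$ gives
\begin{equation}
\label{eq:1-S}
1-S=w\big((n+2)\chi-\theta w\big),
\end{equation}
and from (\ref{eq:Riccati}), (\ref{eq:system}) we get
\begin{equation}
\label{eq:zS}
z'=-2\chi z-\frac{r(1-S)}{\gamma}~,\qquad
S'=\big((1-\theta)w-2\chi\big)S-\frac{(n+2)w(1-S)}{\gamma}~.
\end{equation}
To any solution we associate the functions
\begin{equation}
\label{eq:weights}
\begin{gathered}
\sigma=\frac\gamma n~,\quad b=\frac{n-\gamma}{n-1}~,\quad \zeta=w-n\chi~,\quad
\eta=w-\gamma\chi=(1-\sigma)w+\sigma\zeta,\\
e_0=\frac{nz}{r}~,\quad e_2=n\chi-\frac1r~,\quad \mu=\sigma e_0P~,\quad A=2\mu+\eta e_0-1.
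\end{gathered}
\end{equation}
System (\ref{eq:system}) has been designed so that the next identities hold.

\begin{Lemma}
\label{L:identities}
Any solution to (\ref{eq:system}) satisfies
\begin{gather}
\label{eq:id1}
b'+2\eta=2bw~,\qquad \frac2n\,bw-b'=2\sigma\zeta,\\
\label{eq:id2}
\eta'+\eta e_2=(1-\sigma)w^2+\sigma\zeta^2,\\
\label{eq:id3}
\mu'+\mu(P-\zeta)=AP~,\qquad (\mu P)'+\mu Pe_2=AP^2.
\end{gather}
\end{Lemma}

\Proof
The first equation in (\ref{eq:system}) reads $b'=-2(1-b)w+2\gamma\chi=2bw-2\eta$. Since $\frac{n-1}{n}b=1-\sigma$, we
obtain (\ref{eq:id1}).

Using (\ref{eq:Riccati}), (\ref{eq:system}) and (\ref{eq:1-S}) we compute
$$
\eta'=w'-\gamma'\chi-\gamma\chi'=\frac\eta r+w^2-(2\gamma+n)w\chi+2n\gamma\chi^2.
$$
Hence $\eta'+\eta e_2=w^2-2\gamma w\chi+n\gamma\chi^2$, which is (\ref{eq:id2}).

Next we write $\mu=(\gamma z)(P/r)$. We have $(P/r)'=(P-w)P/r$ and, by (\ref{eq:system}) and (\ref{eq:zS}),
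$(\gamma z)'=z(2\gamma\zeta+nw)-r$. Thus $\mu'=\mu(2\zeta+P-w)+P(e_0w-1)$, and
$$
\mu'+\mu(P-\zeta)=2\mu P-n\chi\mu+P(e_0w-1)=AP,
$$
because $n\chi\mu=\gamma\chi e_0P$. The last identity follows from $P'+Pe_2=P(P-\zeta)$.
\QED

The next lemma provides all the sign conditions that we need.

\begin{Lemma}
\label{L:signs}
System (\ref{eq:system}) has a smooth solution on $(0,k)$ such that
$$
0<S\le1~,\qquad 1\le\gamma\le n~,\qquad \zeta\ge0~,\qquad A\ge0.
$$
\end{Lemma}

\Proof
Put $\beta=0$ if $n=2$, $\beta=2/3$ if $n=3$, and $\beta=1$ if $n\ge4$. The function $G=1+\beta(2q-1)$ satisfies
\begin{equation}
\label{eq:G}
G\ge1~,\qquad G'=2(G-1)w-2\beta\theta qw~,\qquad \frac{n-1}{n+2}\,G-\beta q\ge0.
\end{equation}
Indeed, the last expression equals $\frac14$ if $n=2$, $\frac2{15}(1-q)$ if $n=3$, and $\frac{n-4}{n+2}\,q$ if $n\ge4$.
We are going to show that the conditions
\begin{equation}
\label{eq:region}
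0<S<1~,\qquad G<\gamma<n~,\qquad \zeta>0~,\qquad A>0
\end{equation}
are preserved as $r$ decreases. Notice that $0\le S\le1$ implies
\begin{equation}
\label{eq:chi}
0<\frac{\theta w}{n+2}\le\chi\le\frac1r
\end{equation}
by (\ref{eq:1-S}) and the definition of $S$. The second inequality is strict if $S<1$.

For $R<k$ consider the solution with initial data
$$
\gamma(R)=\frac32~,\qquad S(R)=\frac{n+2}{n+3}~.
$$
By Lemma \ref{L:Bessel} and (\ref{eq:chi}), the values of $G$, $\zeta/w$ and $\eta/w$ at $R$ tend to $1$ as $R\to k$.
Moreover,
$$
A(R)=\frac1{n+3}\Big(\frac{2\gamma}{q}+\frac{n\eta}{w}\Big)\Big|_{r=R}-1\to\frac{3}{n+3}~.
$$
Thus (\ref{eq:region}) holds at $R$, if $R$ is close enough to $k$. Fix such an $R$, and let $(r_0,R]$ be the largest
interval on which the solution exists and satisfies (\ref{eq:region}).

Assume by contradiction that $r_0>0$. Since $1\le\gamma\le n$ and (\ref{eq:chi}) hold, the solution extends beyond $r_0$.
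The functions
$$
z,\quad 1-S,\quad \gamma-G,\quad n-\gamma,\quad \zeta,\quad A
$$
are positive on $(r_0,R]$, and at least one of them vanishes at $r_0$. Any of them that vanishes at $r_0$ has a
nonnegative derivative there. We exclude each case in turn, all functions being evaluated at $r_0$.

\smallskip

$i)$ If $z=0$, then $z'=-r_0/\gamma<0$ by (\ref{eq:zS}). Hence $z>0$.

$ii)$ If $S=1$, then $\chi=\frac{\theta w}{n+2}$, and $S'=w\big(1-\frac{n+4}{n+2}\,\theta\big)>0$ by (\ref{eq:zS}) and
Lemma \ref{L:Bessel}. Hence $S<1$.

$iii)$ If $\gamma=G$, then $ii)$, (\ref{eq:G}) and (\ref{eq:chi}) give
$$
(\gamma-G)'=-2(n-1)G\chi+2\beta\theta qw<-2\theta w\Big(\frac{n-1}{n+2}\,G-\beta q\Big)\le0.
$$
Hence $\gamma>G$.

$iv)$ By (\ref{eq:Riccati}) and (\ref{eq:1-S}), the pair $(n,w/n)$ solves (\ref{eq:system}). It differs from our solution,
so by uniqueness $n-\gamma$ and $\zeta$ cannot both vanish. If $\gamma=n$ and $\zeta>0$, then $\gamma'=2(n-1)\zeta>0$.
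If $\zeta=0$ and $\gamma<n$, then $1-S=w^2(1+\frac2n-\theta)$ and
$$
\zeta'=w'-n\chi'=(1-S)\Big(1-\frac n\gamma\Big)<0.
$$
Hence $\gamma<n$ and $\zeta>0$.

$v)$ Assume $A=0$. Then $\mu'=\mu(\zeta-P)$ by (\ref{eq:id3}). The first equation in (\ref{eq:system}) can be
written as $\gamma'/\gamma=2\zeta-2\eta/\gamma$. Since $e_0=\mu/(\sigma P)>0$, we find
$$
\frac{e_0'}{e_0}=\frac{\mu'}{\mu}-\frac{\gamma'}{\gamma}-\frac{P'}{P}=e_2-2P+\frac{2\eta}{\gamma}~.
$$
We differentiate $A=2\mu+\eta e_0-1$ and use (\ref{eq:id2}) to get
\begin{align*}
\frac{A'}{e_0}&=2\sigma P(\zeta-P)+(\eta'+\eta e_2)-2P\eta+\frac{2\eta^2}{\gamma}\\
&=(1-\sigma)w^2+\sigma\zeta^2+\frac{2\eta^2}{\gamma}-2\sigma P^2-2(1-\sigma)Pw.
\end{align*}
As $0<\zeta\le\eta\le w$, it follows that
$$
\frac{A'}{e_0w^2}\le K:=1+\frac2\gamma-\frac{2\sigma}{q^2}-\frac{2(1-\sigma)}{q}~.
$$
Recall that $q<\frac{n+4}{n+6}<1$, so that $K\le1+2/\gamma-2/q$.
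If $n\ge4$, then $\gamma>2q$ and $K<1-1/q<0$.
If $n=3$, then $\gamma>(1+4q)/3$ and $q<7/9$, whence
$$
K<\frac{4q^2-q-2}{q(1+4q)}<0.
$$
If $n=2$, then $\gamma>1$, $\sigma>1/2$ and $q<3/4$, whence $K<3-q^{-2}-q^{-1}<3-\frac{28}9<0$.
In all cases $A'<0$. Hence $A>0$.

\smallskip

We have reached a contradiction, so (\ref{eq:region}) holds on $(0,R]$.

Now let $R\to k$. The solutions and their derivatives are uniformly bounded on compact subsets of $(0,k)$.
A subsequence converges to a solution on $(0,k)$ that satisfies (\ref{eq:region}) with weak inequalities.
The nonnegative function $z$ cannot vanish, because $z'<0$ at any of its zeros. Thus $S>0$.
\QED

\subsection{The nonlinearity}
~\\
From now on we fix a solution as in Lemma \ref{L:signs}, together with the functions in (\ref{eq:weights}). In particular,
\begin{equation}
\label{eq:signs}
\sigma>0~,\quad b\ge0~,\quad \eta\ge0~,\quad \mu>0~,\quad A\ge0\qquad\text{on $(0,k)$.}
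\end{equation}
Since $0<\chi\le\min\{w/n,1/r\}$, the function $\chi$ is bounded, and $z\to1$ as $r\to0$.
Since $0<S\le1$, we also have that $z\to0$ as $r\to k$. We put
$$
h(r)=\exp\Big(-n\int_0^r\chi\,dt\Big)~,\quad V(r)=\int_r^kt\,h(t)\,dt~,\quad F=nzh~,\quad m=V(0).
$$
Then
\begin{equation}
\label{eq:V}
V'=-rh~,\qquad V''=rh\,e_2~,\qquad F=rh\,e_0~.
\end{equation}
As $e_0+e_2=(n-1)/r$, the radial function $V$ solves $-\Delta V=F$ in $B$ and vanishes on $\partial B$.
It is strictly decreasing, so we can define $f:[0,m]\to\R$ by
$$
f(V(r))=F(r).
$$
The function $f$ is continuous on $[0,m]$ and smooth on $(0,m)$, with $f(0)=0$ and $f(m)=n$.

\begin{Lemma}
\label{L:f}
There exists $c_0>0$, depending only on $n$, such that $f'\ge c_0$ on $(0,m)$.
\end{Lemma}

\Proof
From (\ref{eq:zS}), (\ref{eq:chi}) and $\gamma\le n$ we infer
$$
f'(V(r))=\frac{F'}{V'}=\frac{n(n+2)z\chi}{r}+\frac{n(1-S)}{\gamma}\ge nz\theta\omega+(1-S).
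$$
The term $nz\theta\omega$ is continuous and positive on $(0,k)$, and it has a positive limit at $0$. It remains to bound
$1-S$ from below near $k$. There we have $\theta+2\chi/w\le1/2$, so (\ref{eq:zS}) and $\gamma\ge1$ give
$$
S'\ge w\Big(\frac S2-(n+2)(1-S)\Big)=\Big(n+\frac52\Big)w\,(S-S_0)~,\qquad S_0:=\frac{2n+4}{2n+5}~.
$$
Thus $(S-S_0)\psi^{n+5/2}$ is nondecreasing near $k$. Since it tends to $0$ as $r\to k$, we conclude that
$S\le S_0<1$ near $k$.
\QED

\section{A Rellich type inequality}
\label{S:Rellich}

In this section no assumption is made on the measure of $\Omega$.

\begin{Theorem}
\label{T:Rellich}
Let $\Omega\subset\R^n$ be open and let $\lambda>0$. Assume that there exists $v\in C^2(\Omega)$ such that
$$
0<v<m~,\qquad -\Delta v\ge\lambda f(v)\qquad\text{in $\Omega$.}
$$
Then
$$
\int_\Omega|\Delta u|^2\,dx\ge\lambda\int_\Omega|\nabla u|^2\,dx\qquad\text{for any $u\in C^\infty_c(\Omega)$.}
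$$
\end{Theorem}

\Proof
After a dilation we may suppose that $\lambda=1$. Define $\varrho:\Omega\to(0,k)$ by $v=V(\varrho)$, and put $N=\nabla\varrho$.
In this proof, all the functions of $r$ introduced in Section \ref{S:weights} are evaluated at $r=\varrho(x)$.
By (\ref{eq:V}) we have $-\Delta v=\varrho h\,(\Div N-e_2|N|^2)$ and $f(v)=\varrho h\,e_0$. Thus the assumption on $v$ reads
\begin{equation}
\label{eq:divN}
\Div N\ge e_0+e_2|N|^2.
\end{equation}

Fix $u\in C^\infty_c(\Omega)$ and write
$$
p=\nabla u~,\qquad H=D^2u~,\qquad L=\Delta u~,\qquad H_0=H-\frac Ln\,I.
$$
We introduce the compactly supported $C^1$ vector field
$$
X=b\,(Hp-Lp)+\big(\eta|p|^2+\mu Pu^2\big)N+2\mu u\,p.
$$
Since
\begin{equation}
\label{eq:Bochner}
\Div(Hp-Lp)=|H|^2-L^2,
\end{equation}
we have that
\begin{align*}
\Div X={}&b\big(|H|^2-L^2\big)+(b'+2\eta)\,Hp\cdot N-b'L\,p\cdot N+2\mu uL\\
&+\big(2\mu+\eta\Div N+\eta'|N|^2\big)|p|^2+2(\mu'+\mu P)\,u\,p\cdot N\\
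&+\big(\mu P\Div N+(\mu P)'|N|^2\big)u^2.
\end{align*}
Let $Q_1$ be the sum of $L^2$ and of the four terms in the first line, and let $Q_2$ be the sum of $-|p|^2$ and of the
remaining terms. Thus $L^2-|p|^2+\Div X=Q_1+Q_2$.

Using (\ref{eq:id1}) and $\frac{n-1}nb=1-\sigma$ we write
$$
Q_1=b\big(|H_0|^2+2w\,H_0p\cdot N\big)+\sigma L^2+2L\big(\sigma\zeta\,p\cdot N+\mu u\big).
$$
The matrix $H_0$ is symmetric and trace free, so the square of each of its eigenvalues is at most $\frac{n-1}{n}|H_0|^2$.
Therefore
$$
|H_0|^2+2w\,H_0p\cdot N\ge-\frac{n-1}n\,w^2|p|^2|N|^2.
$$
We recall that $b\ge0$ and $\sigma>0$, and we minimize with respect to $L$. Since $\mu^2/\sigma=\mu Pe_0$, we obtain
\begin{align*}
Q_1&\ge-(1-\sigma)w^2|p|^2|N|^2-\frac1\sigma\big(\sigma\zeta\,p\cdot N+\mu u\big)^2\\
&\ge-\big((1-\sigma)w^2+\sigma\zeta^2\big)|p|^2|N|^2-2\mu\zeta\,u\,p\cdot N-\mu Pe_0\,u^2.
\end{align*}
On the other hand, as $\eta$ and $\mu P$ are nonnegative, (\ref{eq:divN}) gives
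\begin{align*}
Q_2\ge{}&A|p|^2+(\eta'+\eta e_2)|p|^2|N|^2+2(\mu'+\mu P)\,u\,p\cdot N\\
&+\mu Pe_0\,u^2+\big((\mu P)'+\mu Pe_2\big)u^2|N|^2.
\end{align*}
We add the two estimates. The terms $\mu Pe_0u^2$ cancel, and so do the terms containing $|p|^2|N|^2$, by (\ref{eq:id2}).
By (\ref{eq:id3}), what is left is a multiple of a square:
\begin{equation}
\label{eq:pointwise}
|\Delta u|^2-|\nabla u|^2+\Div X\ge A\,\big|\nabla u+Pu\,N\big|^2.
\end{equation}
The right hand side is nonnegative by (\ref{eq:signs}). Integration over $\Omega$ ends the proof.
\QED

\begin{Remark}
The same mechanism can be seen in a simpler identity with constant coefficients. Let $\Omega$ be a bounded domain,
with first Dirichlet eigenvalue $\lambda_1$ and eigenfunction $\varphi>0$. Put $\xi=-\nabla\log\varphi$ and $a=2\lambda_1/n$.
Since $\Div\xi=\lambda_1+|\xi|^2$, one has
\begin{multline*}
|H|^2+\Div\big((|p|^2+2au^2)\xi+2au\,p\big)\\
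=|H+p\otimes\xi+auI|^2+\frac a2\,|p+2u\xi|^2+\frac{n+3}{n}\,\lambda_1|p|^2.
\end{multline*}
Thus $\Lambda(\Omega)\ge\frac{n+3}{n}\lambda_1$. The variable coefficients in (\ref{eq:weights}) serve to make the
argument exact on the ball.
\end{Remark}

\section{A semilinear problem on $\Omega$}
\label{S:semilinear}

In this section $\Omega$ is a smooth and bounded open set such that $|\Omega|<|B|$. For a nonnegative $g\in L^\infty(\Omega)$
we denote by $\mathcal Gg\in H^1_0(\Omega)$ the solution to
$$
-\Delta v=g\quad\text{in $\Omega$.}
$$
We let $g^*$ be the radially nonincreasing rearrangement of $g$, extended by zero to the whole of $B$.

Talenti's inequality \cite{Ta} states that $v=\mathcal Gg$ satisfies
\begin{equation}
\label{eq:Talenti}
v^*(r_1)-v^*(r_2)\le\int_{r_1}^{r_2}\frac1{|\partial B_r|}\Big(\int_{B_r}g^*\,dx\Big)dr\qquad\text{for $0<r_1<r_2\le k$.}
\end{equation}
We recall its derivation, in view of Section \ref{S:Ricci}. Define $r(t)$ by $|B_{r(t)}|=|\{v>t\}|$. For almost every
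$t\in(0,\sup v)$, the isoperimetric inequality, the coarea formula, the Cauchy--Schwarz inequality and the equation for $v$ give
$$
|\partial B_{r(t)}|^2\le\text{Per}(\{v>t\})^2\le-r'(t)\,|\partial B_{r(t)}|\int_{\{v>t\}}g\,dx.
$$
The last integral does not exceed $\int_{B_{r(t)}}g^*\,dx$. To get (\ref{eq:Talenti}), divide by $|\partial B_{r(t)}|^2$ and
integrate over $v^*(r_2)<t<v^*(r_1)$.

Let $\tau=\mathcal G1$ and $\tau_B=(k^2-r^2)/(2n)$ be the torsion functions of $\Omega$ and of $B$. Their integrals
are $\T(\Omega)$ and $\T(B)$. By (\ref{eq:Talenti}), the difference $\tau_B-\tau^*$ is radially nonincreasing and nonnegative.
It is positive near $\partial B$, because $|\Omega|<|B|$. Hence
\begin{equation}
\label{eq:d}
d:=\frac{\T(B)-\T(\Omega)}{|B|^2}\int_BF\,dx>0.
\end{equation}
We say that a nonnegative $g\in L^\infty(\Omega)$ is {\em admissible} if
$$
\int_{B_r}g^*\,dx\le\int_{B_r}F\,dx\qquad\text{for any $r\in(0,k]$.}
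$$

\begin{Lemma}
\label{L:invariant}
If $g$ is admissible and $v=\mathcal Gg$, then $0\le v\le m-d$, and the function $f(v)+c_0d$ is admissible.
\end{Lemma}

\Proof
We have $v\ge0$ by the maximum principle. Since $\int_{B_r}F\,dx=-|\partial B_r|V'(r)$, inequality (\ref{eq:Talenti})
shows that $D:=V-v^*$ is radially nonincreasing. It vanishes on $\partial B$, so it is nonnegative.

By the symmetry of $\mathcal G$ and the Hardy--Littlewood inequality,
$$
\int_\Omega v\,dx=\int_\Omega g\,\tau\,dx\le\int_Bg^*\tau^*\,dx\le\int_BF\tau^*\,dx.
$$
In the last step we used that $g$ is admissible and that the superlevel sets of $\tau^*$ are balls about the origin.
Since $\int_BV\,dx=\int_BF\tau_B\,dx$, we infer
$$
\int_BD\,dx\ge\int_BF(\tau_B-\tau^*)\,dx\ge\frac1{|B|}\int_BF\,dx\int_B(\tau_B-\tau^*)\,dx=d\,|B|.
$$
Here Chebyshev's inequality applies, as both $F=f(V)$ and $\tau_B-\tau^*$ are radially nonincreasing.
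The monotonicity of $D$ now implies that
\begin{equation}
\label{eq:meanD}
\int_{B_r}D\,dx\ge d\,|B_r|\qquad\text{for any $r\in(0,k]$.}
\end{equation}
Letting $r\to0$ we get $m-\sup v\ge d$. Finally, Lemma \ref{L:f} gives
$$
\big(f(v)+c_0d\big)^*\le f(v^*)+c_0d\le F-c_0(D-d)\qquad\text{in $B$,}
$$
and the conclusion follows from (\ref{eq:meanD}).
\QED

\begin{Theorem}
\label{T:semilinear}
Let $\Omega$ be a smooth and bounded open set such that $|\Omega|<|B|$, and define $d$ as in (\ref{eq:d}).
Then there exists $v\in C^\infty(\Omega)$ such that
$$
0<v<m~,\qquad -\Delta v=f(v)+c_0d\ge\Big(1+\frac{c_0d}{n}\Big)f(v)\qquad\text{in $\Omega$.}
$$
\end{Theorem}

\Proof
Start from $g_0=0$ and put $v_i=\mathcal Gg_i$, $g_{i+1}=f(v_i)+c_0d$. By Lemma \ref{L:invariant}, each $g_i$ is well defined
and admissible, and $0\le v_i\le m-d$. Since $f$ is increasing, the maximum principle shows that both sequences are
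nondecreasing. Thus $v_i$ converges to a weak solution $v\in H^1_0(\Omega)$ of $-\Delta v=f(v)+c_0d$, with $0\le v\le m-d$.

The function $v$ is continuous, and $v\ge v_1=c_0d\,\tau>0$ in $\Omega$. As $f$ is smooth on $(0,m)$, elliptic regularity
gives $v\in C^\infty(\Omega)$. The last inequality in the statement holds because $f\le n$.
\QED

\section{Proof of Theorems \ref{T:PS} and \ref{T:stability}}
\label{S:proof}

Both statements are invariant under dilations, so we may assume that $|\Omega|=|B|$.
Let $u\in C^\infty_c(\Omega)$, $u\neq0$. Choose a smooth and bounded open set $\Omega'$ that contains the support of $u$ and
whose closure lies in $\Omega$. Then $|\Omega'|<|B|$ and $\T(\Omega')\le\T(\Omega)$. We apply Theorems \ref{T:semilinear} and
\ref{T:Rellich} on $\Omega'$ to get
$$
\int_\Omega|\Delta u|^2\,dx\ge\Big(1+c\,\big(\T(B)-\T(\Omega')\big)\Big)\int_\Omega|\nabla u|^2\,dx~,\qquad
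c:=\frac{c_0}{n|B|^2}\int_BF\,dx.
$$
The constant $c>0$ depends only on $n$, and $\T(\Omega')<\T(B)$ by (\ref{eq:d}). Taking the infimum over $u$ we obtain
\begin{equation}
\label{eq:final}
\Lambda(\Omega)\ge1\qquad\text{and}\qquad\Lambda(\Omega)\ge1+c\,\big(\T(B)-\T(\Omega)\big).
\end{equation}
The choice $\Omega=B$, together with (\ref{eq:upper}), gives $\Lambda(B)=1$. Thus (\ref{eq:final}) contains the
inequality in Theorem \ref{T:PS}, and the first inequality in (\ref{eq:stability}) with $c_n=c\,\T(B)$.

It is proved in \cite{BDV} that there exists $\kappa_n>0$ such that
$$
1-\frac{\T(\Omega)}{\T(\Omega^*)}\ge\kappa_n\,\alpha(\Omega)^2
$$
for every nonempty open set $\Omega\subset\R^n$ of finite measure. This completes the proof of Theorem \ref{T:stability}.
In particular, $\Lambda(\Omega)=\Lambda(\Omega^*)$ forces $\alpha(\Omega)=0$, which is the last assertion in Theorem \ref{T:PS}.
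\QED

\begin{Remark}
\label{R:sharp}
The exponent $2$ in (\ref{eq:stability}) is optimal. Let $E\neq0$ be a symmetric and trace free matrix, and consider the
ellipsoids $\Omega_t=e^{tE}B$, which have the same measure as $B$. The quotient in (\ref{eq:Lambda}), evaluated at
$U(e^{-tE}x)$, is a smooth function of $t$ and equals $1$ at $t=0$. Its derivative at $t=0$ is a rotation invariant linear
function of $E$. Hence it is a multiple of the trace, and it vanishes. Thus $\Lambda(\Omega_t)\le1+O(t^2)$, while
$\alpha(\Omega_t)$ is of order $|t|$.
\end{Remark}

\section{Proof of Theorem \ref{T:Ricci}}
\label{S:Ricci}

Multiplying the metric by a constant changes neither $\Theta$ nor the sign of the Ricci curvature. So we may assume that
$\vol(\Omega)=\Theta|B|$, and we have to show that $\Lambda(\Omega)\ge1$. Given $u\in C^\infty_c(\Omega)$, choose a smooth
open set $\Omega'$, relatively compact in $\Omega$, that contains the support of $u$. Then $\vol(\Omega')<\Theta|B|$.

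Brendle's isoperimetric inequality \cite{Br} states that
$$
\text{Per}(W)\ge n\,(\Theta|B_1|)^{1/n}\vol(W)^{\frac{n-1}{n}}
$$
for any smooth and bounded domain $W\subset\mathcal M$. By approximation, it holds for bounded sets of finite perimeter.
In other words, the measure $\Theta^{-1}\vol$ and the perimeter $\Theta^{-1}\text{Per}$ satisfy the Euclidean
isoperimetric inequality.

We use the measure $\Theta^{-1}\vol$ in all integrals on $\Omega'$, including those that define $\T(\Omega')$.
For $g\ge0$ on $\Omega'$, we let $g^*$ be the radially nonincreasing function on $B\subset\R^n$ such that
$$
|\{g^*>t\}|=\Theta^{-1}\vol(\{g>t\})\qquad\text{for any $t>0$.}
$$
With these conventions the derivation of (\ref{eq:Talenti}) is unchanged. The rest of Section \ref{S:semilinear} only
uses the symmetry of $\mathcal G$, the maximum principle, elliptic regularity and the Hardy--Littlewood inequality, all of which hold
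on $\Omega'$. We obtain a smooth function $v$ on $\Omega'$ such that $0<v<m$ and $-\Delta v\ge f(v)$.

Now we repeat the proof of Theorem \ref{T:Rellich} with $\lambda=1$, where $H$ is the Riemannian Hessian of $u$. The only
change is in (\ref{eq:Bochner}), which by Bochner's formula becomes
$$
\Div(Hp-Lp)=|H|^2-L^2+\text{Ric}(p,p).
$$
Accordingly, (\ref{eq:pointwise}) is replaced by
$$
|\Delta u|^2-|\nabla u|^2+\Div X\ge A\,\big|\nabla u+Pu\,N\big|^2+b\,\text{Ric}(\nabla u,\nabla u).
$$
The right hand side is nonnegative, because $A\ge0$ and $b\ge0$ by (\ref{eq:signs}). We integrate over $\Omega'$ and
conclude that $\Lambda(\Omega)\ge1$.
\QED

\end{document}
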